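\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[letterpaper,margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section}
\numberwithin{lem}{section}
\numberwithin{prop}{section}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\eps}{\varepsilon}

\title{Steady plane flows with nonzero net force and zero velocity at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct steady two-dimensional Navier--Stokes flows which tend to zero at infinity and carry a nonzero net force. Outside an obstacle with one axis of symmetry, we treat small multiples of any symmetric, compactly supported data of zero flux for which the Stokes paradox occurs, and we compute the force to leading order. In the whole plane, we treat small symmetric forces with nonzero integral, as well as a class of arbitrarily large forces. The solutions are zero energy limits of a damped problem. A single logarithmic term fixes the sign of the vorticity, and this sign yields a decay estimate which is independent of the damping.
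\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Let $\mathscr O\subset\R^2$ be compact, let $\Omega=\R^2\setminus\mathscr O$, and let $\eps>0$. We study the problem
\begin{equation}\label{e:ns}
\begin{gathered}
-\Delta u+u\cdot\nabla u+\nabla p=\eps f,\qquad \dv u=0\qquad\text{in }\Omega,\\
u=\eps a\ \text{ on }\partial\Omega,\qquad u(x)\to0\ \text{ as }|x|\to\infty .
\end{gathered}
\end{equation}
The difficulty is the condition at infinity. The linearized problem usually has no solution satisfying it. This is the Stokes paradox.

Write $x^*=(x_1,-x_2)$, and call a vector field $v$ \emph{symmetric} if $v(x^*)=v(x)^*$. We assume throughout that $\mathscr O^*=\mathscr O$, that $a\in H^1(\R^2)$ and $f\in H^{-1}(\R^2)$ are symmetric and compactly supported, and that $\dv a=0$ in $\Omega$. If $\Omega$ is connected and Lipschitz, every symmetric $H^{1/2}$ boundary velocity of zero total flux is the trace of such an $a$. After rescaling, $\mathscr O$ and the supports of $a$ and $f$ lie in the open unit disk $B_1$. Solutions are understood in the weak sense of Section~\ref{s:not}.

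Suppose first that $\mathscr O$ is not polar; it suffices that $\mathscr O$ contain a line segment. Then the Stokes problem
\[
-\Delta U+\nabla P=f,\quad \dv U=0\ \text{ in }\Omega,\qquad U=a\ \text{ on }\partial\Omega,\qquad \nabla U\in L^2,
\]
has a unique solution. It tends at infinity to $c\,e_1$, for a number $c$ depending linearly on $(a,f)$. The paradox occurs exactly when $c\neq0$. Our first theorem shows that the nonlinear term removes it.

\begin{thm}\label{t:ext}
Suppose $\mathscr O$ is not polar and $c\ne0$. For every sufficiently small $\eps>0$, the problem \eqref{e:ns} has a symmetric solution with $\nabla u\in L^2$ and
\begin{equation}\label{e:decay}
|u(x)|\le C|x|^{-1/8}\log|x|\qquad\text{for }|x|\ge2,
\end{equation}
where $C$ may depend on $\eps$. The net force on the fluid is $Fe_1$, with
\begin{equation}\label{e:force}
F=\big(4\pi c+o(1)\big)\frac{\eps}{\log(1/\eps)}\qquad\text{as }\eps\to0.
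\end{equation}
\end{thm}

\noindent\textbf{Remarks.} 1. The net force is the flux of momentum out of a large disk. We define it by
\begin{equation}\label{e:Fdef}
F=\int(\nabla u-u\otimes u):\nabla Z,
\end{equation}
where $Z\in C_0^\infty(\R^2)$ is any divergence free field equal to $e_1$ near $\overline{B_1}$. The equation shows that $F$ does not depend on $Z$.

\noindent 2. A classical example is a pair of equal disks, mirror images of one another, spinning at equal rates in opposite directions, with $f=0$. Jeffery \cite{jeffery} found in 1922 that $c\ne0$ in this case. Theorem~\ref{t:ext} shows that slowly spinning disks nevertheless admit a steady flow which is at rest at infinity.

\smallskip
Our second theorem is for the whole plane, where the net force is prescribed: $F=\eps\int f_1$.

\begin{thm}\label{t:plane}
Let $\mathscr O=\emptyset$, $a=0$, and let $f\in C_0^\infty(\R^2)$ be symmetric. Then \eqref{e:ns} has a smooth symmetric solution, with $\nabla u\in L^2$ and obeying \eqref{e:decay}, in each of the following cases:
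\begin{enumerate}
\item $\curl f\ge0$ for $x_2>0$, and $\eps>0$ is arbitrary;
\item $\int f_1\ne0$, and $\eps>0$ is sufficiently small.
\end{enumerate}
\end{thm}

\noindent\textbf{Remarks.} 1. Case (1) includes $f=g(|x|)e_1$ with $g$ nonincreasing, of any size.

\noindent 2. Dilating $Z$ in \eqref{e:Fdef} gives $\liminf_{R\to\infty}R^{-1}\int_{R<|x|<2R}|u|^2\ge |F|/C$. Hence a solution with $F\neq0$ is never $o(|x|^{-1/2})$. The expected rate is $|x|^{-1/3}$, and we do not prove it.

\noindent 3. We do not treat data without symmetry, or the case $c=0$, and we do not prove uniqueness.

\subsection{Background and context}
Leray \cite{leray} constructed solutions of the exterior problem with finite Dirichlet integral, but could not verify the condition at infinity. After the work of Gilbarg and Weinberger \cite{gw} and Amick \cite{amick}, Korobkov, Pileckas and Russo \cite{kpr} proved that every such solution converges to some constant vector. The remaining question is whether this constant can be prescribed. For a small nonzero constant, Finn and Smith \cite{fs} obtained a solution by perturbing the Oseen equations, and Korobkov and Ren \cite{kr} showed that Leray's method yields the prescribed limit for flow past an obstacle at small Reynolds number.

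For the zero constant there is no such linear approximation, and existence is a long-standing open problem even for small data; see Chapter XII of \cite{galdi}. Positive results are known under two reflection symmetries \cite{pr,yamazaki}, near a fast rotating flow \cite{hw}, and, in the rotating frame, around a rotating obstacle \cite{hmn}. In the whole plane, Guillod, Korobkov and Ren \cite{gkr} obtained a solution vanishing at infinity for every compactly supported force with zero integral. For a force with nonzero integral, their theorem requires a sufficiently large velocity at infinity.

Two reflection symmetries force both $c$ and $F$ to vanish. One reflection forces neither. For $F\ne0$, Guillod and Wittwer \cite{guw} gave formal and numerical evidence for a solution which decays like $|x|^{-1/3}$ along a thin jet, resembling the boundary layer jet of Bickley \cite{bickley}. To our knowledge, no steady solution with compactly supported data, nonzero net force, and zero velocity at infinity has previously been shown to exist. Theorems~\ref{t:ext} and~\ref{t:plane} provide such solutions.

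\subsection{Discussion of methods and outline of proof}
Our treatment of the logarithmic term parallels the work of Christiansen and Datchev \cite{cd} on the resolvent $(-\Delta+\kappa^2)^{-1}$ of a planar obstacle. As $\kappa\to0$, their expansion has a constant term, one rank one term of size $1/\log\kappa$, and remainders which are small by a power of $\kappa$. They isolate the rank one term and find its coefficient from a scalar equation. This term is what enforces decay at infinity when $\kappa>0$, and it disappears in the limit.

We likewise add $\kappa^2u$ to the equation and let $\kappa\to0$. The rank one term is now the Stokes flow of a point force $Fe_1$. The nonlinearity cuts off its logarithm at distance about $1/\eps$ rather than $1/\kappa$, so the term survives the limit. Because it is only logarithmically small, it dominates the vorticity on a suitable circle. The maximum principle then gives the vorticity one sign in the upper half plane outside that circle. This is done in Section~\ref{s:log}. The scalar equation obtained there is of the kind familiar from the matched expansions of Proudman and Pearson \cite{pp}.

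Far away the flow is not perturbative, and the sign replaces smallness. In Section~\ref{s:sign} we test the vorticity equation against the angle seen from a point of the axis. The nonlinear term becomes a quadratic form with a nonnegative kernel, and this gives decay uniformly in $\kappa$. Symmetrizing the Biot--Savart kernel to exploit a sign is an idea from the time-dependent Euler equations \cite{isg,iln}. We have not seen this particular test function used for the present problem.

Section~\ref{s:damp} collects the facts about the damped problem which need no sign. Apart from standard material (Sobolev inequalities, Galerkin's method, the maximum principle, interior elliptic estimates) and one characterization of polar sets, the proofs are self-contained.

\subsection{Notation and conventions}\label{s:not}
\begin{itemize}
\item $\HH=\{x_2>0\}$, $B_r=\{|x|<r\}$, and $\mathcal A_r=\{r<|x|<2r\}$. Polar coordinates are $(r,\theta)$.
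\item $\|\cdot\|$ is the norm of $L^2(\R^2)$, and $(u\otimes u):\nabla Z=\sum_{i,j} u_iu_j\partial_jZ_i$.
\item $\nabla^\perp=(\partial_2,-\partial_1)$, and $\omega=\curl u=\partial_1u_2-\partial_2u_1$. Thus $\curl\nabla^\perp\psi=-\Delta\psi$. If $u$ is symmetric, then $\omega$ is odd in $x_2$. We put $\omega_\pm=\max(\pm\omega,0)$.
\item $w(r)=\frac1{2\pi}\int_0^{2\pi}u_1(r,\theta)\,d\theta$ and $E(r)=\int_{|x|>r}|\nabla u|^2$. By symmetry, $u_2$ has mean zero on circles.
\item $\chi_r(x)=\chi(|x|/r)$, where $\chi$ is a fixed smooth nondecreasing function which is $0$ on $[0,1]$ and $1$ on $[2,\infty)$.
\item $\mathscr O$ is \emph{polar} if $C_0^\infty(\Omega)$ is dense in $H^1(\R^2)$.
\item $\mathcal V$ is the space of divergence free fields in $C_0^\infty(\Omega)$, extended by zero. $V$ is its closure in $H^1(\R^2)$, and $\dot V$ is its completion in the norm $\|\nabla\varphi\|+\|\varphi\|_{L^2(B_2)}$.
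\item A weak solution of the first three conditions in \eqref{e:ns} is a field $u\in\eps a+\dot V$ with $\int\nabla u:\nabla\varphi+(u\cdot\nabla u)\cdot\varphi=\eps\langle f,\varphi\rangle$ for all $\varphi\in\mathcal V$. The Stokes solution $U\in a+\dot V$ is defined in the same way, with $\eps=1$ and no nonlinear term.
\item When $\eps$ is small, $L=\log(1/\eps)$. No constant depends on $\kappa$ unless we say so.
\end{itemize}

\section{The damped problem}\label{s:damp}

\subsection{Existence and basic properties}
We work in one of two cases. In the \emph{exterior case}, $\mathscr O$ is not polar and $\eps$ is small. In the \emph{plane case}, $\mathscr O=\emptyset$, $a=0$, and $f$ is smooth. For $\kappa\in(0,1]$, a \emph{damped solution} is a symmetric $u\in\eps a+V$ such that
\begin{equation}\label{e:damped}
\int\nabla u:\nabla\varphi+\kappa^2u\cdot\varphi+(u\cdot\nabla u)\cdot\varphi=\eps\langle f,\varphi\rangle\qquad\text{for all }\varphi\in V.
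\end{equation}
Taking $\varphi=v:=u-\eps a$ gives
\begin{equation}\label{e:energy}
\|\nabla v\|^2+\kappa^2\|v\|^2=\eps\langle f,v\rangle-\eps\int\Big(\nabla a:\nabla v+\kappa^2a\cdot v+(v\cdot\nabla a)\cdot v+\eps(a\cdot\nabla a)\cdot v\Big).
\end{equation}

In the exterior case we have $\|v\|_{L^2(B_2)}\le C\|\nabla v\|$. Otherwise a sequence in $C_0^\infty(\Omega)$ would converge in $H^1_{\rm loc}$ to a nonzero constant, and by Lemma A.2 of \cite{cd} this happens only if $\mathscr O$ is polar. So the right side of \eqref{e:energy} is at most $C\eps(\|\nabla v\|+\|\nabla v\|^2)$, and
\begin{equation}\label{e:extbd}
\|\nabla u\|+\|u\|_{L^2(B_2)}\le C\eps\qquad\text{in the exterior case.}
\end{equation}
In the plane case, \eqref{e:energy} bounds $\|u\|_{H^1}$ for each fixed $\kappa$. In both cases Galerkin's method, applied in the symmetric subspace of $V$, produces a damped solution. (For antisymmetric $\varphi$, both sides of \eqref{e:damped} vanish.)

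We use interior regularity in the following form, which follows by bootstrapping the interior estimates for the Stokes system in Chapter IV of \cite{galdi}. If $u$ solves the unforced equation with $0\le\kappa\le1$ in a bounded smooth domain $D$, if $\|u\|_{H^1(D)}\le N$, and if $K\subset D$ is compact, then
\begin{equation}\label{e:int}
\|u\|_{C^k(K)}\le C(k,K,D,N)\|u\|_{H^1(D)}.
\end{equation}
Thus a damped solution is smooth on $\{|x|\ge1\}$, and $u$ and $\omega$ tend to zero at infinity. On this set,
\begin{equation}\label{e:vort}
-\Delta\omega+\kappa^2\omega+u\cdot\nabla\omega=0,\qquad \omega(x_1,0)=0 .
\end{equation}
By the maximum principle, for $\rho\geq1$ the supremum of $|\omega|$ outside $B_\rho$ is attained on $\partial B_\rho$, and
\begin{equation}\label{e:max}
\omega\ge0\text{ on }\HH\cap\partial B_\rho\quad\Longrightarrow\quad\omega\ge0\text{ in }\HH\setminus B_\rho .
\end{equation}
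Moreover, $e^{-\kappa|x|/2}$ is a supersolution wherever $|u|\le\kappa$, so $\omega$ decays exponentially, with constants depending on $\kappa$.

The flux of $u$ through $\partial B_1$ is zero. Hence on $\{|x|\ge1\}$ we have $u=\nabla^\perp\psi$ with $\psi$ odd in $x_2$. From $\dv u=0$ we get $\partial_ru_1=-\omega\sin\theta-r^{-1}\partial_\theta u_2$, so for $1\le r\le s$,
\begin{equation}\label{e:w'}
w'(r)=-\frac1\pi\int_0^\pi\omega\sin\theta\,d\theta,\qquad |w(s)-w(r)|^2\le CE(r)\log(s/r).
\end{equation}
Finally, the Poincar\'e, Sobolev, and trace inequalities show that $\tilde u=u-w(r)e_1$ obeys
\begin{equation}\label{e:sob}
r^{-1}\|\tilde u\|_{L^2(\mathcal A_r)}+r^{-1/2}\|\tilde u\|_{L^4(\mathcal A_r)}+r^{-1/3}\|\tilde u\|_{L^3(\partial B_{2r})}\le C\|\nabla u\|_{L^2(\mathcal A_r)} .
\end{equation}

\subsection{Testing the vorticity equation}
The next lemma expresses the fact that the axis and the damping can only absorb vorticity.

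\begin{lem}\label{l:sub}
Let $u$ be a damped solution. Let $\phi\ge0$ be smooth on $\overline\HH$ and zero on $B_1$, with $\phi$ and $\nabla\phi$ bounded and $\Delta\phi$ compactly supported. Then
\[
-\int_\HH\omega_\pm\,u\cdot\nabla\phi\le\int_\HH\omega_\pm\,\Delta\phi .
\]
\end{lem}

\begin{proof}
Let $S$ be smooth and convex, with $S=0$ on $(-\infty,\delta]$ for some $\delta>0$, and $0\le S'\le1$. By \eqref{e:vort}, $(-\Delta+u\cdot\nabla)S(\pm\omega)\le0$, and $S(\pm\omega)$ vanishes near the axis. Multiply by $\phi(1-\chi_T)$, integrate by parts over $\HH$, and let $S(t)$ tend to $\max(t,0)$. The terms containing derivatives of $\chi_T$ are bounded by $C\|\omega\|_{L^2(\mathcal A_T)}(1+\|u\|)$, which tends to zero as $T\to\infty$.
\end{proof}

The first consequence is a damped version of an estimate going back to Amick \cite{amick}; see \cite{gkr} for related estimates without symmetry.

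\begin{lem}\label{l:amick}
Every damped solution satisfies, for $1\le r\le R$,
\begin{equation}\label{e:amick}
w(r)^2\le C\big(1+\log(R/r)\big)E(r)+CR^{-1}E(r)^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{e:w'} it is enough to take $r=R$. Write $E=E(R)$. Apply Lemma~\ref{l:sub} to $\omega_+$ with $\phi=\theta\chi_R$, and to $\omega_-$ with $\phi=(\pi-\theta)\chi_R$. The function $\theta$ is harmonic and $\nabla\theta\cdot\nabla\chi_R=0$, so adding the results and using \eqref{e:sob} gives
\[
-\int_\HH\chi_R\,\omega\,u\cdot\nabla\theta\le\pi\int_\HH|\omega|\big(|u||\nabla\chi_R|+|\Delta\chi_R|\big)\le CE^{1/2}\big(|w(R)|+E^{1/2}+R^{-1}\big).
\]
On the left, replace $u$ by $w(|x|)e_1$. By Wirtinger's inequality on circles, the $L^2$ norm of $|x|^{-1}(u-w(|x|)e_1)$ outside $B_R$ is at most $E^{1/2}$, so the replacement costs $O(E)$. Since $-\partial_1\theta=r^{-1}\sin\theta$, by \eqref{e:w'} what remains is
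\[
-\pi\int_R^\infty\chi_R\,ww'\,dr=\frac\pi2\int_R^{2R}(\partial_r\chi_R)\,w^2\,dr\ge\frac\pi4w(R)^2-CE .
\]
Absorbing the term $CE^{1/2}|w(R)|$ completes the proof.
\end{proof}

In the plane case, \eqref{e:energy} gives $\|\nabla u\|^2\le C\eps(|w(1)|+\|\nabla u\|)$. Together with \eqref{e:amick} for $r=R=1$, this bounds $\|\nabla u\|+\|u\|_{L^2(B_2)}$ uniformly in $\kappa$, for any $\eps$. If $\eps$ is small, take instead $r=1$ and $R=1/\eps$. Then $|w(1)|\le C(L^{1/2}\|\nabla u\|+\eps)$, and hence $\|\nabla u\|\le C\eps L^{1/2}$. So in both cases, for small $\eps$,
\begin{equation}\label{e:bothbd}
\|\nabla u\|+\|u\|_{L^2(B_2)}\le C\eps L .
\end{equation}

Consequently, for fixed $\eps$, there are damped solutions $u_\kappa$, with $\kappa\to0$ along a sequence, which converge weakly in $H^1_{\rm loc}(\R^2)$ and, by \eqref{e:int}, in $C^\infty_{\rm loc}(\{|x|\ge1\})$. We call the limit $u$ a \emph{limit solution}. It is a symmetric weak solution of the first three conditions in \eqref{e:ns}, and it inherits \eqref{e:extbd}, \eqref{e:w'}, \eqref{e:sob}, and \eqref{e:bothbd}. What must be proved is that it tends to zero.

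\section{Vorticity of one sign}\label{s:sign}

The goal of this section is the following estimate, in which nothing is assumed to be small.

\begin{prop}\label{p:decay}
Let $\rho\ge2$ and $N>0$. Suppose $u$ is a damped solution with $\|\nabla u\|+\|u\|_{L^2(B_2)}\le N$ and with $\omega\ge0$ on $\HH\cap\partial B_\rho$. Then \eqref{e:decay} holds with $C$ depending only on $\rho$ and $N$.
\end{prop}

\subsection{A positive kernel}
For $x,y\in\HH$, put $d=|x-y|$ and $d_*=|x-y^*|$. The Dirichlet Green function of $\HH$ is $G(x,y)=\frac1{2\pi}\log(d_*/d)$, and we write $Gq(x)=\int_\HH G(x,y)q(y)\,dy$. We have
\begin{equation}\label{e:dd}
d^2d_*^2=(x_1-y_1)^4+2(x_1-y_1)^2(x_2^2+y_2^2)+(x_2^2-y_2^2)^2
\end{equation}
and
\[
\nabla_xG=\frac{y_2}{\pi d^2d_*^2}\Big(-2x_2(x_1-y_1),\ (x_1-y_1)^2+y_2^2-x_2^2\Big).
\]
It follows that
\begin{equation}\label{e:gradG}
|\nabla_xG|=\frac{y_2}{\pi dd_*},\qquad x\cdot\nabla_xG=\frac{x_2y_2(|y|^2-|x|^2)}{\pi d^2d_*^2}.
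\end{equation}
For $b\in\R$, let $\theta_b(x)\in(0,\pi)$ be the polar angle of $x-be_1$.

\begin{lem}\label{l:kernel}
Let $q$ be bounded and exponentially decaying on $\HH$, and let $v=\nabla^\perp Gq$. Then
\[
-\int_\HH q\,v\cdot\nabla\theta_b=\int_\HH\!\int_\HH K_b(x,y)q(x)q(y)\,dx\,dy,
\]
where
\begin{equation}\label{e:K}
K_b(x,y)=\frac{x_2y_2\big(|x-be_1|^2-|y-be_1|^2\big)^2}{2\pi\,|x-be_1|^2\,|y-be_1|^2\,d^2d_*^2}\ge0 .
\end{equation}
\end{lem}

\begin{proof}
By translation, we may take $b=0$. Then $-v\cdot\nabla\theta_0=|x|^{-2}\,x\cdot\nabla Gq$. Insert the second formula of \eqref{e:gradG}. The double integral converges absolutely, so we may average it with the one in which $x$ and $y$ are exchanged. This replaces $|x|^{-2}$ by $\frac12(|x|^{-2}-|y|^{-2})$ and gives \eqref{e:K}.
\end{proof}

\subsection{Integral estimates}
For the rest of the section, $u$ is as in Proposition~\ref{p:decay}, and constants depend only on $\rho$ and $N$. Put
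\[
q=\chi_\rho\omega,\qquad v=\nabla^\perp Gq .
\]
By \eqref{e:max}, $q\ge0$ in $\HH$.

We first compare $u$ and $v$. We have $-\Delta(\chi_\rho\psi)=q-q_0$, where $q_0=2\nabla\chi_\rho\cdot\nabla\psi+\psi\Delta\chi_\rho$ is supported in $\overline{\mathcal A_\rho}$ and is bounded by $C$, thanks to \eqref{e:int}. The fields $\nabla^\perp(\chi_\rho\psi)$ and $\nabla^\perp G(q-q_0)$, the latter extended symmetrically, have the same divergence and curl on $\R^2$ and tend to zero. So they are equal. Thus $u-v=\nabla^\perp((1-\chi_\rho)\psi)-\nabla^\perp Gq_0$ in $\HH\setminus B_\rho$, and \eqref{e:gradG} gives
\begin{equation}\label{e:uv}
|u(x)-v(x)|\le C|x|^{-2}\qquad\text{in }\HH\setminus B_\rho .
\end{equation}

\begin{lem}\label{l:mor}
For $R\ge2\rho$, we have
\begin{equation}\label{e:impulse}
\int_{\HH\cap B_R}x_2\,q\le CR^{3/2}
\end{equation}
and
\begin{equation}\label{e:pair}
\int_{\HH\cap B_R}\int_{\HH\cap B_R}\frac{x_2y_2(x_1-y_1)^2}{d^2d_*^2}\,q(x)q(y)\,dx\,dy\le CR .
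\end{equation}
\end{lem}

\begin{proof}
Fix $\eta\in C_0^\infty((-4,-2))$ with $\eta\ge0$ and $\int\eta=1$. Let $\eta_R(b)=R^{-1}\eta(b/R)$, and put
\[
\Theta=\int\theta_b\,\eta_R(b)\,db .
\]
This is the Poisson integral of a smooth function which is constant near $\pm\infty$. It is harmonic and smooth on $\overline\HH$, with $0\le\Theta\le\pi$, and by scaling $|\nabla\Theta|\le C/R$. On $\HH\cap B_R$ we have $x_1-b\ge R$ for $b$ in the support of $\eta_R$, so $\Theta\le x_2/R$ there.

Apply Lemma~\ref{l:sub} to $\omega_+$ with $\phi=\chi_\rho\Theta$. This gives
\[
-\int_\HH q\,u\cdot\nabla\Theta\le\int_{\HH\cap\mathcal A_\rho}\omega\big(\Theta\,u\cdot\nabla\chi_\rho+\Theta\Delta\chi_\rho+2\nabla\Theta\cdot\nabla\chi_\rho\big)\le\frac CR .
\]
By \eqref{e:uv}, replacing $u$ by $v$ on the left costs at most $CR^{-1}\int q|x|^{-2}\le CR^{-1}\|\omega\|$. Hence, by Lemma~\ref{l:kernel},
\begin{equation}\label{e:Kbd}
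\int_\HH\!\int_\HH\Big(\int K_b(x,y)\eta_R(b)\,db\Big)q(x)q(y)\,dx\,dy\le\frac CR .
\end{equation}
The integrand is nonnegative, so we may restrict to $x,y\in B_R$. Then $|x-be_1|$ and $|y-be_1|$ are at most $5R$. The quantity
\[
P(b)=|x-be_1|^2-|y-be_1|^2=(x_1-y_1)(x_1+y_1-2b)+x_2^2-y_2^2
\]
is affine in $b$. With respect to $\eta_R\,db$, its variance is a fixed positive multiple of $R^2(x_1-y_1)^2$, and its mean differs from $x_2^2-y_2^2$ by at most $10R|x_1-y_1|$. Therefore
\[
C\int P(b)^2\eta_R(b)\,db\ge R^2(x_1-y_1)^2+(x_2^2-y_2^2)^2 .
\]
By \eqref{e:dd}, the right side is at least $d^2d_*^2/8$. Inserting this lower bound into \eqref{e:Kbd} gives \eqref{e:impulse}. Inserting instead the lower bound $R^2(x_1-y_1)^2$ gives \eqref{e:pair}.
\end{proof}

Since $w(r)\to0$ as $r\to\infty$, summing \eqref{e:impulse} over dyadic annuli and using \eqref{e:w'} gives
\begin{equation}\label{e:wdecay}
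0\le w(r)=\frac1\pi\int_{\HH\setminus B_r}\frac{x_2\,\omega}{|x|^2}\le Cr^{-1/2}\qquad\text{for }r\ge2\rho .
\end{equation}
So the mean velocity of a limit solution tends to zero. It remains to upgrade this to a pointwise bound.

\subsection{Pointwise decay}
For $R\ge16\rho$, let $M_R=\sup_{|y|\ge R/2}|\omega(y)|$.

\begin{lem}\label{l:point}
If $|x|=R\ge16\rho$, then $|u(x)|\le C(RM_R^2)^{1/4}\log R+CR^{-1/2}$.
\end{lem}

\begin{proof}
By symmetry and continuity we may take $x\in\HH$. By \eqref{e:uv} and \eqref{e:gradG}, it is enough to estimate $\int_\HH y_2q(y)(dd_*)^{-1}dy$. Where $d\ge R/2$, we have $d_*\ge d\ge\max(R/2,|y|/3)$, so this region contributes $O(R^{-1/2})$ by \eqref{e:impulse}. The region $d\le1$ contributes $O(M_R)$, which is acceptable because $M_R\le C$.

The rest is covered by $O(\log R)$ shells $s/2\le d<s$ with $1\le s\le R/2$. Fix such an $s$, and put
\[
D=\{y\in\HH\colon|y-x|<s\},\qquad T=x_2+s,\qquad m=\int_Dy_2\,q(y)\,dy .
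\]
On the shell, $d_*\ge\max(d,x_2)\ge T/3$. So the shell contributes at most $Cm/(sT)$, and we may assume $m>0$.

On $D$ we have $y_2q\le TM_R$. Hence a vertical strip of half-width $\ell:=m/(8sTM_R)$ carries at most half of $m$. Thus the pairs $(y,y')\in D\times D$ with $|y_1-y_1'|>\ell$ carry at least $m^2/2$ of the product measure. For all pairs in $D\times D$, we have $|y-y'|\le2s$ and $|y-(y')^*|\le4T$. Now \eqref{e:pair}, with $2R$ in place of $R$, gives
\[
\frac{m^2\ell^2}{s^2T^2}\le CR,\qquad\text{that is,}\qquad\Big(\frac m{sT}\Big)^4\le CRM_R^2 .
\]
Summing over the shells proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:decay}]
For $2\le|x|\le32\rho$ the estimate follows from \eqref{e:int}. For $R\ge16\rho$, we bound $M_R$ by the method of Gilbarg and Weinberger \cite{gw}. Let $\xi=\chi_{R/8}(1-\chi_{R/2})$ and $X=\|\nabla(\xi\omega)\|$.

Since $\xi=1$ on $\mathcal A_{R/4}$, there is $r\in(R/4,R/2)$ with $\int_{\partial B_r}|\omega||\nabla\omega|\le CX/R$. The function $\omega$ vanishes where this circle meets the axis, so $\omega^2\le CX/R$ on the whole circle. By the maximum principle, $RM_R^2\le CX$. Lemma~\ref{l:point} then gives
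\begin{equation}\label{e:uX}
|u(x)|\le CX^{1/4}\log R+CR^{-1/2}\qquad\text{for }|x|=R .
\end{equation}

Multiplying \eqref{e:vort} by $\xi^2\omega$ and integrating gives
\begin{equation}\label{e:X}
X^2\le\int\omega^2|\nabla\xi|^2+\int\xi\,\omega^2|u||\nabla\xi| .
\end{equation}
By \eqref{e:sob} and \eqref{e:wdecay}, the $L^4$ norm of $u$ on the support of $\xi$ is at most $CR^{1/2}$. By Ladyzhenskaya's inequality, $\|\xi\omega\|_{L^4}\le CX^{1/2}$. Hence $X^2\le CR^{-2}+CR^{-1/2}X^{1/2}$, and so $X\le CR^{-1/3}$. By \eqref{e:uX}, $|u|\le C$ on $\{|x|\ge2\}$. With this information \eqref{e:X} improves to $X^2\le C/R$, and \eqref{e:uX} becomes \eqref{e:decay}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:plane} in case (1)]
A damped solution is smooth on $\R^2$, and its vorticity satisfies $(-\Delta+\kappa^2+u\cdot\nabla)\omega=\eps\curl f\ge0$ in $\HH$. It vanishes on the axis and at infinity, so $\omega\ge0$ in $\HH$. By the uniform bound following Lemma~\ref{l:amick}, Proposition~\ref{p:decay} applies with $\rho=2$ and with $N$ independent of $\kappa$. Hence every limit solution obeys \eqref{e:decay}. It is smooth by interior regularity.
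\end{proof}

\section{The logarithmic term}\label{s:log}

We now show that the sign hypothesis of Proposition~\ref{p:decay} holds for small data. In this section $\eps$ is small, $u$ is a limit solution, $F$ is its net force, and constants do not depend on $\eps$. Fix a smooth function $\zeta$ equal to $1$ near $[0,1]$ and supported in $[0,2)$, and take $Z=\nabla^\perp(x_2\zeta(|x|))$ in \eqref{e:Fdef}. We use three radii:
\[
\rho=L^4,\qquad R_1=\eps^{-1}L^{-9},\qquad R_0=\eps^{-1}L^{-7}.
\]

The first lemma separates the logarithmic term from the others. It holds in both the exterior and the plane case.

\begin{lem}\label{l:inner}
We have
\begin{equation}\label{e:omexp}
\omega(x)=\frac{x_2}{|x|^2}\Big(\frac F{2\pi}+O(\eps L^{-3})\Big)\qquad\text{for }|x|=\rho,
\end{equation}
and
\begin{equation}\label{e:scalar}
w(R_1)=w(1)-\frac F{4\pi}\log R_1+O(\eps L^{-3}).
\end{equation}
\end{lem}

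\begin{proof}
Let $D=\{1<|x|<R_0\}$. By \eqref{e:bothbd} and \eqref{e:w'}, we have $|w(r)|\le C\eps L^{3/2}$ for $1\le r\le R_0$. Summing \eqref{e:sob} over dyadic annuli gives
\[
\|u\|_{L^4(D)}^2\le CR_0\eps^2L^3=C\eps L^{-4}.
\]
In $D$ we have $\Delta\omega=u\cdot\nabla\omega=\curl\dv(u\otimes u)$. The operator $\Delta^{-1}\curl\dv$ is a bounded Fourier multiplier on $\R^2$. Hence
\[
e:=\Delta^{-1}\curl\dv(\mathbf 1_D\,u\otimes u)\qquad\text{obeys}\qquad\|e\|\le C\eps L^{-4}.
\]
The function $e$ is odd in $x_2$. So $\omega-e$ is odd and harmonic in $D$, with $L^2(D)$ norm $O(\eps L)$, and
\begin{equation}\label{e:laurent}
\omega=e+\sum_{n=1}^\infty(\alpha_nr^{-n}+\beta_nr^n)\sin n\theta,\qquad|\alpha_n|+R_0^{n+1}|\beta_n|\le Cn\,\eps L .
\end{equation}
The bounds on the coefficients come from taking the $L^2$ norm of the $n$th mode over $1<r<3/2$ and over $2R_0/3<r<R_0$.

To identify $\alpha_1$, note that $\int\nabla u:\nabla Z=\int\omega\curl Z$ and $\curl Z=-(r\zeta''+3\zeta')\sin\theta$. The modes with $n\ge2$ are orthogonal to $\curl Z$. For $n=1$,
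\[
-\pi\int_1^2(\alpha_1r^{-1}+\beta_1r)(r\zeta''+3\zeta')\,r\,dr=2\pi\alpha_1 .
\]
The quadratic term in \eqref{e:Fdef} is $O(\eps^2L^2)$. Therefore
\begin{equation}\label{e:alpha}
F=2\pi\alpha_1+O(\eps L^{-4}).
\end{equation}

Only the first mode of \eqref{e:laurent} contributes to $w'$ in \eqref{e:w'}. Integrating from $1$ to $R_1$ gives
\[
w(R_1)-w(1)=-\frac{\alpha_1}2\log R_1-\frac{\beta_1}4(R_1^2-1)+O(L^{1/2}\|e\|).
\]
Since $|\beta_1|R_1^2\le C\eps L^{-3}$, this and \eqref{e:alpha} prove \eqref{e:scalar}.

For \eqref{e:omexp}, use $|\sin n\theta|\le n|\sin\theta|$. On $\partial B_\rho$, the series in \eqref{e:laurent} equals $\rho^{-1}\sin\theta\,(\alpha_1+O(\eps L/\rho))$. To estimate $e$ there, apply \eqref{e:int} to the rescaled solution $\rho u(\rho x)$, whose $H^1$ norm on $\{1/4<|x|<4\}$ is $O(\rho\eps L^{3/2})$. This gives $|\Delta e|=|u\cdot\nabla\omega|\le C\eps^2L^3\rho^{-2}$ for $\rho/2\le|x|\le2\rho$. By the interior gradient estimate for the Laplacian, on $\partial B_\rho$ we have
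\[
|\nabla e|\le C\rho^{-2}\|e\|+C\eps^2L^3\rho^{-1}\le C\eps L^{-4}\rho^{-2}.
\]
Integrating along the circle from the axis, where $e=0$, gives $|e|\le C\eps L^{-4}\rho^{-1}|\sin\theta|$. With \eqref{e:alpha}, this proves \eqref{e:omexp}.
\end{proof}

In the exterior case $F$ is unknown, and \eqref{e:scalar} is the equation which determines it.

\begin{lem}\label{l:force}
In the exterior case, every limit solution satisfies \eqref{e:force}.
\end{lem}

\begin{proof}
Since $\log R_1\sim L$, by \eqref{e:scalar} it is enough to show that $w(1)=\eps c+o(\eps)$ and $w(R_1)=o(\eps)$.

By \eqref{e:extbd}, $\eps^{-1}u-a$ is bounded in $\dot V$. Any weak limit of $\eps^{-1}u$ as $\eps\to0$ solves the Stokes problem, and so equals $U$. Outside $B_1$, the vorticity of $U$ is harmonic and square integrable, so it has no $\sin\theta$ mode. By \eqref{e:w'}, the mean of $U_1$ is the same on all circles of radius at least $1$, and hence it equals $c$. Thus $w(1)=\eps c+o(\eps)$.

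To estimate $w(R_1)$ we return to the damped solutions $u_\kappa$ converging to $u$, and mark the associated quantities by a subscript $\kappa$. Consider radii $r\in[2^{-J}R_1,R_1]$, where $J=O(\log L)$ is an integer fixed below. By \eqref{e:amick} with $R=1/\eps$,
\begin{equation}\label{e:wk}
w_\kappa(r)^2\le CE_\kappa(r)\log L+C\eps E_\kappa(r)^{1/2}.
\end{equation}
With \eqref{e:extbd}, this gives $|w_\kappa(r)|\le C\eps(\log L)^{1/2}$. Letting $\kappa\to0$ and using \eqref{e:scalar}, we obtain a first bound on the force:
\begin{equation}\label{e:Fcrude}
|F|\le C\eps L^{-1}(\log L)^{1/2}.
\end{equation}

We use \eqref{e:Fcrude} to show that little energy is dissipated beyond $R_1$. Put
\[
Y=\nabla^\perp\big(\chi_r(\psi_\kappa-w_\kappa(r)x_2)\big),\qquad\varphi=Y+w_\kappa(r)(e_1-Z).
\]
The field $\varphi$ vanishes near $\overline{B_1}$ and equals $u_\kappa$ outside $B_{2r}$. Cutting off its stream function, which is odd, shows that $\varphi\in V$. By \eqref{e:sob}, and Poincar\'e's inequality for the odd function $\psi_\kappa-w_\kappa(r)x_2$, we have $\|\nabla Y\|_{L^2(\mathcal A_r)}\le C\|\nabla u_\kappa\|_{L^2(\mathcal A_r)}$. Inserting $\varphi$ into \eqref{e:damped} gives
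\begin{equation}\label{e:flux}
\int\nabla u_\kappa:\nabla Y+\kappa^2\int u_\kappa\cdot\varphi=w_\kappa(r)F_\kappa+\int(u_\kappa\otimes u_\kappa):\nabla Y,
\end{equation}
where $F_\kappa$ is defined by \eqref{e:Fdef} with our fixed $Z$, so that $F_\kappa\to F$.

The first term of \eqref{e:flux} is at least $E_\kappa(2r)-C_0\|\nabla u_\kappa\|^2_{L^2(\mathcal A_r)}$, with $C_0$ an absolute constant. The second is at least $-\kappa^2\int_{B_{2r}}|u_\kappa||\varphi|$, which tends to zero with $\kappa$. In the last term, $\nabla Y=\nabla u_\kappa$ outside $B_{2r}$, so the integral over that region is a boundary term of size at most $\int_{\partial B_{2r}}|u_\kappa|^3$. By \eqref{e:sob}, the whole last term is $O(r\eps^3(\log L)^{3/2})=O(\eps^2L^{-8})$. Using \eqref{e:Fcrude}, we conclude that when $\kappa$ is small enough, depending on $\eps$,
\[
E_\kappa(2r)\le C_0\big(E_\kappa(r)-E_\kappa(2r)\big)+C\eps^2L^{-1}\log L .
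\]
Thus $E_\kappa(2r)\le\vartheta E_\kappa(r)+C\eps^2L^{-1}\log L$, where $\vartheta=C_0/(1+C_0)<1$. Let $J$ be the least integer with $\vartheta^J\le1/L$. Iterating from $r=2^{-J}R_1$ and using \eqref{e:extbd} gives $E_\kappa(R_1)\le C\eps^2L^{-1}\log L$. Inserting this into \eqref{e:wk} and letting $\kappa\to0$ shows that $w(R_1)=o(\eps)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ext}, and of Theorem~\ref{t:plane} in case (2)]
Reflecting in the $x_2$ axis if necessary, we may assume that $c>0$ in the exterior case and that $\int f_1>0$ in the plane case. Let $u$ be a limit solution. In the exterior case Lemma~\ref{l:force} gives \eqref{e:force}, and in the plane case $F=\eps\int f_1$. Either way, $F\ge\eps/(CL)$ for small $\eps$, so $F$ dominates the error in \eqref{e:omexp}.

Fix such an $\eps$. Then there is $\delta>0$ with $\omega\ge\delta\sin\theta$ on $\HH\cap\partial B_\rho$. The functions $\omega_\kappa$ converge to $\omega$ in $C^1(\partial B_\rho)$, and all of them vanish on the axis. Hence $\omega_\kappa\ge0$ on $\HH\cap\partial B_\rho$ for small $\kappa$. By \eqref{e:bothbd} and Proposition~\ref{p:decay}, the $u_\kappa$ obey \eqref{e:decay} with a constant independent of $\kappa$. Therefore $u$ obeys \eqref{e:decay}, and it solves \eqref{e:ns}.
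\end{proof}

\end{document}
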